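\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathpazo,hyperref}
\usepackage[top=1in,bottom=1in,left=0.8in,right=0.8in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Roman{assumption}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\one{\mathbf 1}\def\eps{\varepsilon}\def\ph{\varphi}
\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cP{\mathcal P}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\cc{\mathrm{c.c.}}

\title{Synchronization in Load-Balancing Networks:\\ Asymptotic Independence Fails with Two Choices and in Light Traffic}
\author{Claude}
\date{Autonomous unpublished manuscript}

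\begin{document}
\maketitle

\begin{abstract}
We consider $N$ parallel queues under the $SQ(d)$ policy, which sends each job to the shortest of $d$ randomly sampled queues. The ansatz of Bramson, Lu and Prabhakar asserts that for every local service discipline, service distribution and load below one, the queues become independent in equilibrium as $N\to\infty$. We show that it is false for every $d\ge2$, including $d=2$, and at arbitrarily small loads. The servers use round-robin scheduling, and the service distribution has a bounded hazard rate and an exponential moment. In equilibrium, with probability exponentially close to one, the fraction of queues holding at least two jobs oscillates by an amount that does not vanish as $N\to\infty$. The cause is a partial synchronization of the servers' time slices. The proof reduces the network to an equation for the phases of these slices, shows that this equation has a supercritical Hopf bifurcation, and transfers the instability to the stationary network by a change of measure.
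\end{abstract}

\section{Introduction}

In the $SQ(d)$, or supermarket, model, jobs arrive to $N$ servers at rate $\lambda N$, where $\lambda<1$, and each job joins the shortest of $d$ queues chosen at random. For exponential service times, the large-$N$ dynamics is described by a system of ODEs, and the stationary distributions converge to its fixed point \cite{VDK,Mit}. The doubly exponential tail of that fixed point, already present for $d=2$, is known as the power of two choices.

For general service times, the transient behavior is described by hydrodynamic equations \cite{ALR,AR}. Steady-state calculations need something more, namely that the stationary network is close to a fixed point of such equations. Bramson, Lu and Prabhakar \cite{BLP10,BLP12} formulated this as an ansatz: for every $d\ge 2$, every $\lambda<1$, every service distribution of unit mean and every local service discipline, any fixed number of queues become independent in equilibrium as $N\to\infty$, with a uniquely determined marginal law. Here \emph{local} means that a server schedules its jobs without looking at other queues.

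One might expect the ansatz to be safest when $d=2$ and the load is light, since the interaction between queues is then weakest. We show that it fails there, under one of the most common scheduling disciplines.

\subsection{Prior Work}

Stability of the $N$-server network holds in great generality \cite{Bra}. The ansatz was proved in \cite{BLP12} for first-in-first-out (FIFO) service with a decreasing hazard rate, and for a given general service distribution when the load is small enough. It underlies the tail asymptotics of \cite{BLP13} and the insensitivity calculations of \cite{BLP10}. Aghajani, Li and Ramanan \cite{ALR} introduced a hydrodynamic PDE for $SQ(2)$ with FIFO service, and proposed the study of its equilibrium behavior. The hydrodynamic limit was established in \cite{AR}. Its invariant states were characterized in \cite{AgR}, where convergence of the stationary distributions is conjectured for a large class of service distributions. Global attraction for hyperexponential job sizes is studied in \cite{VH}, and the processor sharing model in \cite{VMM}. We know of no published counterexample to the ansatz.

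The closest negative result is due to Rybko, Shlosman and Vladimirov \cite{RSV}. They constructed a multiclass network whose mean-field limit has periodic states at high load, in violation of the Poisson hypothesis. Its mechanism and model differ from ours. The description of weakly coupled oscillators by their phases goes back to Kuramoto \cite{Kur}; see \cite{Dai} for general couplings, and \cite{FJ,LRT} for synchronization in computer systems. We also use two classical ideas: the normal form for a Hopf bifurcation \cite{Kuz}, and the comparison of entrance and exit probabilities of Freidlin and Wentzell \cite{FW}. The versions that we need are proved below.

\subsection{Contributions}

\begin{enumerate}
\item We disprove the ansatz for every $d\ge2$ and every sufficiently small load (Theorem \ref{thm_main}). The result concerns the stationary $N$-server network itself, and the dependence is visible in the queue lengths.
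\item The counterexample uses ordinary round-robin scheduling, which ignores job sizes. It also holds for foreground-background scheduling with a quantum. The service distribution satisfies the regularity assumption of \cite{ALR}.
\item We derive an equation for the phases of the servers, with exponential error bounds that are uniform in light traffic (Theorem \ref{thm_avg}), and show that its uniform state can be unstable (Theorem \ref{thm_trap}).
\end{enumerate}

Section \ref{sec_model} describes the network and Section \ref{sec_phase} the phase equation. The results are stated in Section \ref{sec_main} and proved in Section \ref{sec_proof}. Section \ref{sec_disc} discusses what remains open.

\section{A Load Balancing Network with Time Slicing}\label{sec_model}

\subsection{Model Description}

There are $N$ servers of unit speed. Jobs arrive in a Poisson stream of rate $\Lambda N$, and their sizes are i.i.d.\ copies of a random variable $v$. The load is $\lambda=\Lambda\E v$. Each job samples $d\geq2$ queues, with or without replacement, and joins the shortest, with ties broken uniformly.

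Let $X_i(t)$ be the number of jobs at server $i$, let $S_\ell(t)$ be the fraction of servers with at least $\ell$ jobs, and let $B(t)=NS_1(t)$ be the number of busy servers. Put $P_d(x,y)=\sum_{j=0}^{d-1}x^jy^{d-1-j}$. If $X_i=\ell$, the arrival intensity $a_i$ at server $i$ satisfies
\begin{equation}\label{rates}
a_i=\Lambda P_d(S_\ell,S_{\ell+1})+O(\Lambda/N),\qquad a_i\le d\Lambda S_\ell^{d-1}.
\end{equation}
The error term vanishes for sampling with replacement. The total arrival intensity at the busy servers is at most $N\Lambda S_1^d$.

We construct the network from independent Poisson processes $\Pi_1,\dots,\Pi_N$ of unit intensity on $\mathbb R\times[0,d\Lambda]$, whose points are marked with job sizes. A point $(t,y)$ of $\Pi_i$ is accepted as an arrival if $y\le a_i(t-)$. The workload $V_i$ at server $i$ is at most that of the $M/G/1$ queue that accepts all points of $\Pi_i$. If $d\lambda<1$, these $N$ independent queues are simultaneously empty at arbitrarily early and late times. Hence the network has a unique stationary version, which is exchangeable. We denote its law by $\P$.

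\subsection{Assumptions}

\begin{assumption}[Service discipline]\label{asm_disc}
All servers use the same non-idling rule, which depends only on the server's current busy period. Service is given in slices: the selected job runs for a quantum $q$, or until it finishes if that is sooner. When a job is preempted, every job then present that has not yet had a slice receives one before the preempted job runs again.
\end{assumption}

Round robin \cite{Kle}, in which new and preempted jobs join the end of the line, satisfies this assumption. So does the foreground-background discipline \cite{Sch}, which selects a job that has had the fewest slices.

Except in the statement of Theorem \ref{thm_main}, we measure time in quanta, so that $q=1$. Let $\T=\mathbb R/\Z$, identified with $[0,1)$. Given $k\in\mathbb N$ and $\sigma>0$, let $\nu$ be the law on $\T$ of $j/k-\sigma E$, where $j$ is uniform on $\{0,\dots,k-1\}$ and $E$ is an independent unit exponential variable. It has a density of bounded variation. With $\omega_\ell=2\pi\ell$ and $e_\ell(\ph)=e^{i\omega_\ell\ph}$, its Fourier coefficients are
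\begin{equation}\label{nuhat}
\hat\nu(\ell)=\int e_{-\ell}\,d\nu=\frac{\one\{k\text{ divides }\ell\}}{1-i\omega_\ell\sigma}.
\end{equation}

\begin{assumption}[Arrivals and service distribution]\label{asm_serv}
For parameters $K,\lambda\in(0,1)$ and $\eps$ with $1/\eps\in\mathbb N$, set $\Lambda=K\lambda^{1-d}$ and $M=\eps^{-2}$. A job is
\begin{itemize}
\item \emph{long} with probability $p$, and then its size is $M$ plus a unit exponential variable;
\item \emph{medium} with probability $\eps$, and then its size has law $\nu$ on $(0,1)$;
\item \emph{tiny} otherwise, and then its size is uniform on $(0,\eps^2)$.
\end{itemize}
The probability $p$ is chosen so that $\Lambda\E v=\lambda$.
\end{assumption}

Such a $p$ exists for small $\eps$, and $\Lambda pM\to\lambda$ as $\eps\to0$. The law of $v$ has a bounded density and is exponential beyond $M$, so its hazard rate is bounded. Medium and tiny jobs are called \emph{short}; each needs only one slice. The typical number of busy servers is
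\[ n=\lambda N. \]

\subsection{The Phase of a Server}

Suppose server $i$ holds exactly one long job at time $t$. Let $b_i(t)$ be the service that this job has received, and let $R_i(t)$ be the remaining work of the short jobs present. The \emph{phase} of the server is
\begin{equation}\label{phase}
\ph_i(t)=t+R_i(t)-b_i(t)\pmod 1 .
\end{equation}
Since the server does not idle, the phase is constant between arrivals, and it jumps by the size of each arriving short job. When $R_i$ is small, the slices of the long job end at times close to $\ph_i+\Z$.

Our state descriptor $m^N(t)$ is the empirical probability measure of the phases of all servers that hold exactly one long job. If there are none, let it be Lebesgue measure. Under $\P$, the law of the process $m^N$ is invariant under integer time shifts.

\section{A Phase Approximation}\label{sec_phase}

\subsection{Description of the Phase Equation}

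We write $\|m\|$ for the total variation norm of a complex measure on $\T$, and $\cP$ for the set of probability measures. Measures are identified with their densities, so that $\one$ is Lebesgue measure. Let
\[ \|f\|_{BL}=\|f\|_\infty+\operatorname{Lip}(f),\qquad \|m\|_*=\sup\{|\langle f,m\rangle|:\|f\|_{BL}\le1\}.\]
The norm $\|\cdot\|_*$ metrizes weak convergence on the compact set $\cP$.

For $s=(s_j)_{j\ge1}$ in the unit ball of $\mathbb B=L^\infty(\T;\ell^1)$, put $s_0=1$ and $\alpha_j=KP_d(s_j,s_{j+1})$ for $j\geq0$. Define $u_j(\ph,t)$, for $\ph\le t\le\ph+1$, by $u_0=1$ and
\begin{equation}\label{ueq}
\partial_tu_j=\alpha_{j-1}(t)(u_{j-1}-u_j),\qquad u_j(\ph,\ph)=0,\qquad j\ge1 .
\end{equation}
Let $\bar u_j(\ph,\cdot)$ be the periodic extension of $u_j(\ph,\cdot)$ from $[\ph,\ph+1)$. For small $K$ and $\|m\|<3$, Lemma \ref{lem_A} shows that
\begin{equation}\label{seq}
s_j(t)=\int_\T\bar u_j(\ph,t)\,m(d\ph),\qquad j\ge1,
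\end{equation}
has a unique solution $s=s(\cdot\,;m)$ in that ball. For this solution, set
\[ A(\ph;m)=\sum_{j\ge1}u_j(\ph,\ph+1). \]

\begin{definition}
The \emph{phase equation} is
\begin{equation}\label{PE}
\dot m=\cL(m)=\nu*\big(A(m)m\big)-A(m)m,\qquad m\in\cP .
\end{equation}
Its solution map is denoted by $\Phi_t$.
\end{definition}

We also need a perturbed equation. Let $\chi=\cos(\omega_k\,\cdot)$ and $\Gamma f(\ph)=\int f(\ph+x)\nu(dx)$. For $0\le\delta\le1/4$, define the probability kernel and generator
\[
\nu^\delta_\ph(dx)=\big(1+\delta[\chi(\ph+x)-\Gamma\chi(\ph)]\big)\nu(dx),\qquad
\cK^\delta f(\ph)=\int\big(f(\ph+x)-f(\ph)\big)\nu_\ph^\delta(dx).
\]
Define $\cL^\delta$ by $\langle f,\cL^\delta(m)\rangle=\langle A(m)\cK^\delta f,m\rangle$, so that $\cL^0=\cL$. Let $\Phi^\delta_t$ be the solution map obtained by following $\cL^\delta$ up to time $1$ and $\cL$ afterwards.

\subsection{Interpretation of the Phase Equation}

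This subsection is heuristic and is not used in the proofs. In light traffic, almost every busy server holds a single long job. It receives a job only if all $d$ sampled servers are busy, which happens at a rate of order $\Lambda\lambda^{d-1}=K$ per server. Tiny jobs wait during a slice of the long job and are cleared when the slice ends. So the number of waiting jobs is a birth process that is reset at the times $\ph+\Z$. Its tail probabilities are the $u_j$, equation \eqref{seq} averages them over the servers, and $A(\ph;m)$ is the mean number of arrivals per quantum.

A fraction $\eps$ of the arrivals are medium, and these move the phase. This gives \eqref{PE} on the time scale $1/\eps$. Modulo $1/k$, each medium job moves the phase slightly backwards. Because $A$ depends on the phase, this drift can draw the servers together. The drift is of order $\sigma$, while the accompanying diffusion is of order $\sigma^2$, so the drift prevails when $\sigma$ is small.

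\section{Main Results}\label{sec_main}

\subsection{Failure of Asymptotic Independence}

\begin{theorem}\label{thm_main}
For every $d\ge2$ there are $\lambda_0,c>0$ with the following property. For every $\lambda\in(0,\lambda_0)$ there are a quantum $q>0$ and a service distribution with unit mean, bounded hazard rate and a finite exponential moment, such that the stationary $SQ(d)$ network with arrival rate $\lambda N$ satisfies
\begin{equation}\label{main1}
\P\Big\{\inf_{a\in\mathbb R}\frac1q\int_0^q|S_2(t)-a|\,dt\ge c\lambda\Big\}\ge1-e^{-c\lambda N}\quad\text{for all large }N,
\end{equation}
and
\begin{equation}\label{main2}
\liminf_{N\to\infty}\Big(\P\{X_1\ge2,\,X_2\ge2\}-\P\{X_1\ge2\}\P\{X_2\ge2\}\Big)\ge c^2\lambda^2 .
\end{equation}
This holds under round robin, and under every other discipline satisfying Assumption \ref{asm_disc}.
\end{theorem}

By \eqref{main2}, two queue lengths are not asymptotically independent along any subsequence. By \eqref{main1} and a union bound, the oscillation is present, with high probability, in every one of exponentially many consecutive quanta.

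\subsection{Instability of the Uniform State}

\begin{theorem}\label{thm_trap}
For every $d\ge2$ one can choose $k$, then an arbitrarily small $K$, and then $\sigma$, so that the following holds. There are a closed set $\cT\subset\cP$ with $\one\notin\cT$, an integer $T_0\geq1$ and $\eta_0>0$ such that:
\begin{enumerate}
\item[(a)] if $m\in\cT$, $m'\in\cP$ and $\|m'-\Phi_{T_0}m\|_*\le\eta_0$, then $m'\in\cT$;
\item[(b)] for every sufficiently small $\delta>0$ there is a positive multiple $T$ of $T_0$ such that every $m'\in\cP$ with $\|m'-\Phi^\delta_T\one\|_*\le\eta_0$ belongs to $\cT$.
\end{enumerate}
\end{theorem}

Thus $\cT$ is a trap, and an arbitrarily small perturbation leads from the uniform state into it.

\subsection{Convergence of the State Descriptor}

Let $\P^\delta$ be the law of the network that agrees with $\P$ up to time $0$ and is then modified as follows. A medium job that arrives during $(0,1/\eps]$ to a server with exactly one long job and phase $\ph$ has size distribution $\nu^\delta_\ph$. The modification is stopped at the first time $t\geq0$ at which $B(t)>2n$. Note that $\P^0=\P$.

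\begin{theorem}\label{thm_avg}
Fix $k$, $\sigma$ and $K\le K_0(d)$, where $K_0(d)>0$ is small enough. For every $T\in\mathbb N$ and $\eta>0$ there are $c,\lambda_0>0$ with the following property. Suppose Assumptions \ref{asm_disc} and \ref{asm_serv} hold with $\lambda<\lambda_0$ and $\eps<\eps_0(\lambda)$. Then for every $\delta\in[0,1/4]$ and all large $N$,
\begin{align}
\P^\delta\big\{\|m^N(T/\eps)-\Phi_T^\delta m^N(0)\|_*>\eta\big\}&\le e^{-cn},\label{avg1}\\
\P\Big\{\int_0^1\big|S_2(t)/\lambda-s_1(t;m^N(0))\big|\,dt>\eta\Big\}&\le e^{-cn}.\label{avg2}
\end{align}
\end{theorem}

It is essential that $c$ does not depend on $\lambda$ or $\eps$.

\section{Proofs of Main Theorems}\label{sec_proof}

\subsection{Properties of the Functional $A$}

In this subsection, $C$ and the constants in $O(\cdot)$ depend only on $d$, and $K$ is small.

\begin{lemma}\label{lem_A}
For $\|m\|<3$, equation \eqref{seq} has a unique solution in the unit ball of $\mathbb B$. The maps $m\mapsto s(\cdot\,;m)$ and $m\mapsto A(m)\in C(\T)$ are analytic and commute with rotations. They satisfy $\|s(\cdot\,;m)\|_{\mathbb B}+\|A(m)\|_{BL}\le CK$ and
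\begin{equation}\label{lip}
\int_\T\|s(t;m)-s(t;m')\|_{\ell^1}dt+\|A(m)-A(m')\|_\infty\le CK\|m-m'\|_* .
\end{equation}
If $m(\T)=1$, then in the sense of distributions,
\begin{equation}\label{s1}
s_1'=K(1-s_1^d)-\vartheta m,\qquad\text{where }\ \vartheta=1-\exp\Big(-\int_\T\alpha_0\Big).
\end{equation}
If $m\in\cP$, then $A(m)\ge\vartheta\ge K/2$.
\end{lemma}

\begin{proof}
Equation \eqref{ueq} is a linear ODE in $\ell^1$ whose coefficients are bounded by $dK$. So $u$ is analytic in $s$, and $\|u\|_{\ell^1}\le CK$. Replacing $s$ by $\tilde s$ changes $u(\ph,t)$ by at most $CK\int_\T\|s-\tilde s\|_{\ell^1}$. Hence the right side of \eqref{seq} is an analytic contraction of the unit ball, and it is also a contraction for the norm of $L^1(\T;\ell^1)$. This gives existence, uniqueness, analyticity and equivariance.

For $\ph\le\ph'\le t\le\ph+1$, the ODE gives $\|u(\ph,t)-u(\ph',t)\|_{\ell^1}\le CK(\ph'-\ph)$. So $A$ is $CK$-Lipschitz in $\ph$, and so is $\ph\mapsto\bar u(\ph,\cdot)$ as a map into $L^1(\T;\ell^1)$. By duality, $\int\bar u(\ph,\cdot)(m-m')(d\ph)$ has norm at most $CK\|m-m'\|_*$ in that space. The contraction property now gives \eqref{lip}.

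Finally, $u_1(\ph,t)=1-\exp(-\int_\ph^t\alpha_0)$, so $\partial_t\bar u_1=\alpha_0(1-\bar u_1)-\vartheta\delta_\ph$. Integrating against $m$ and using $\alpha_0(1-s_1)=K(1-s_1^d)$ gives \eqref{s1}. If $m\in\cP$, all $s_j$ and $u_j$ are nonnegative and $\alpha_0\ge K$, which gives the last claim.
\end{proof}

It follows that $\Phi_t$ and $\Phi_t^\delta$ are well defined on $\cP$. Since $\cK^\delta$ is bounded for $\|\cdot\|_{BL}$, the lemma also shows that $\cL^\delta$ is Lipschitz on $\cP$ for $\|\cdot\|_*$. By Gronwall's inequality, so are $\Phi_t$ and $\Phi^\delta_t$.

\begin{lemma}\label{lem_exp}
Let $m(\T)=1$ and $\|m\|<3$, and let $\xi$ be the primitive of $\one-m$ with mean zero. Then
\begin{equation}\label{expand}
A=\vartheta+\tilde A+O(K^{d+3}),\qquad \tilde A'=K^{d+1}H_m(\xi)+K\tilde A+O(K^{d+3}),
\end{equation}
where $\vartheta=K+O(K^{d+1})$ and $\tilde A=O(K^{d+1})$. Here $H_m$ is a polynomial whose nonconstant coefficients differ by $O(K)$ from those of $(\frac12+x)^{d-1}$. All terms are analytic in $m$, and the bounds hold in $L^\infty(\T)$.
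\end{lemma}

\begin{proof}
Since $\|s\|_{\mathbb B}=O(K)$, we have $\alpha_j=O(K^d)$ uniformly in $j\ge1$. By \eqref{ueq} and \eqref{seq}, $\sum_{j\ge2}(|u_j|+|s_j|)=O(K^{d+1})$. In turn, $\alpha_j=O(K^{d+2})$ for $j\ge2$, so $\sum_{j\ge3}|u_j|=O(K^{2d+3})$. With $h=s_1^{d-1}$ we also get $\alpha_1=Kh+O(K^{2d})$. As $2d+1\ge d+3$, the equation for $u_2$ gives the first expansion, with
\[ \tilde A(\ph)=K\int_\ph^{\ph+1}h(t)u_1(\ph,t)\,dt=O(K^{d+1}). \]
Write $\bar h$ and $\bar s$ for the means of $h$ and $s_1$. Using $\partial_\ph u_1=-\alpha_0(\ph)(1-u_1)$ and $\alpha_0=K(1+s_1)+O(K^3)$, we find
\[
\tilde A'=K\vartheta h-K\alpha_0\bar h+\alpha_0\tilde A
=K\vartheta s_1^{d-1}-K^2\bar h(1+s_1)+K\tilde A+O(K^{d+3}).
\]
Integrating \eqref{s1} gives $\vartheta=K+O(K^{d+1})$, and then $s_1=\bar s+K\xi+O(K^{d+1})$. By \eqref{seq}, $\bar s=K/2+O(K^2)$. The second expansion follows, with
\[ K^{d+1}H_m(x)=K\vartheta(\bar s+Kx)^{d-1}-K^2\bar h(1+\bar s+Kx).\qedhere\]
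\end{proof}

\subsection{Proof of Theorem \ref{thm_trap}}

Put $\beta=(d-1)2^{2-d}$. Constants in $O_k(\cdot)$ may depend on $k$ and $d$.

\medskip\noindent\emph{Step 1: The linearization.}
By symmetry, $A(\one)$ is a constant $A_0=K+O(K^{d+1})$. By \eqref{lip}, the derivative of $A$ at $\one$ is continuous for $\|\cdot\|_*$. It commutes with rotations, so it is convolution with a continuous function $W$. The derivative of $\cL$ at $\one$ is therefore
\[ \mathsf L\mu=(\nu-\delta_0)*(A_0\mu+W*\mu),\qquad
\mathsf Le_\ell=\gamma_\ell e_\ell,\qquad \gamma_\ell=(\hat\nu(\ell)-1)\big(A_0+\hat W(\ell)\big). \]
Differentiate \eqref{expand} at $\one$ in the direction $e_\ell$, where $\ell\ne0$. The derivative of $\xi$ is $-e_\ell/(i\omega_\ell)$, and Cauchy's estimate bounds the derivatives of the remainders. Uniformly in $\ell$,
\[ \hat W(\ell)=\frac{K^{d+1}H_\one'(0)}{\omega_\ell^2+iK\omega_\ell}+O(K^{d+3}). \]
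As $H'_\one(0)=\beta+O(K)$ is real, $\im\hat W(\ell)=-K^{d+2}\beta/\omega_\ell^3+O(K^{d+3})$.

If $k$ does not divide $\ell$, then $\re\gamma_\ell\le-K/2$. If $\ell$ is a positive multiple of $k$, then \eqref{nuhat} gives
\[
\re\gamma_\ell=\frac{\omega_\ell^2\sigma\,(A_0+\re\hat W(\ell))}{1+\omega_\ell^2\sigma^2}\,(\sigma_\ell-\sigma),\qquad
\sigma_\ell=\frac{-\im\hat W(\ell)}{\omega_\ell(A_0+\re\hat W(\ell))}=K^{d+1}\Big(\frac{\beta}{\omega_\ell^4}+O(K)\Big).
\]
For $K$ small, depending on $k$, we have $\sigma_k>0$ and $\sigma_{jk}\le\sigma_k/2$ for all $j\ge2$. Also $\gamma_{-\ell}=\overline{\gamma_\ell}$.

The operator $\mathsf L+A_0$ is convolution with an integrable function, and hence is compact on the space of measures. On the invariant subspace $\mathbb Y=\{\hat\mu(0)=\hat\mu(\pm k)=0\}$, the spectrum of $\mathsf L$ is thus $\{-A_0\}\cup\{\gamma_\ell:\ell\ne0,\pm k\}$. For $\sigma=\sigma_k$, this compact set lies in the open left half-plane. Since $\mathsf L$ is norm continuous in $\sigma$, there are $\gamma_*>0$ and an equivalent norm $|\cdot|_{\mathbb Y}$ such that $|e^{t\mathsf L}|_{\mathbb Y}\le e^{-\gamma_*t}$ for all $\sigma$ near $\sigma_k$.

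\medskip\noindent\emph{Step 2: The normal form.}
The map $\cL$ is analytic, commutes with rotations, and takes values of total mass zero. So the quadratic term of $\cL(\one+ze_k+\bar ze_{-k})$ has the form $g_2z^2e_{2k}+\cc$, where $\cc$ denotes the complex conjugate. For $\sigma$ near $\sigma_k$, set
\[ \kappa=\frac{g_2}{2\gamma_k-\gamma_{2k}},\qquad m_z=\one+(ze_k+\kappa z^2e_{2k}+\cc). \]
By the same symmetry, there are $g$ and $g_3$, continuous in $\sigma$, such that
\begin{equation}\label{Lmz}
\cL(m_z)=\big((\gamma_kz+g|z|^2z)e_k+2\gamma_k\kappa z^2e_{2k}+g_3z^3e_{3k}+\cc\big)+O(|z|^4).
\end{equation}
Write $m\in\cP$ as $m_z+w$, with $z=\hat m(k)$ and $w\in\mathbb Y$. Near $\one$, the phase equation becomes
\begin{equation}\label{NF}
\begin{aligned}
\dot z&=\gamma_kz+g|z|^2z+O\big(|z|^4+|z||w|_{\mathbb Y}+|w|_{\mathbb Y}^2\big),\\
\dot w&=\mathsf Lw+O\big(|z|^3+|z||w|_{\mathbb Y}+|w|_{\mathbb Y}^2\big).
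\end{aligned}
\end{equation}
In \eqref{Lmz} and \eqref{NF} the constants may depend on $k$ and $K$, but they are uniform for $\sigma$ near $\sigma_k$.

\medskip\noindent\emph{Step 3: The bifurcation is supercritical.}
We show that $\re g<0$ at $\sigma=\sigma_k$, if $k$ is large and then $K$ is small. We compute the entropy production $\mathcal E(m)=\langle\log m,\cL(m)\rangle$ at $m_z$ in two ways.

By \eqref{Lmz}, $\cL(m_z)$ is the derivative of $m_z$ along $\dot z=\gamma_kz+g|z|^2z$, plus terms that contribute $O(|z|^5)$ to $\mathcal E$. The entropy $\int m_z\log m_z=|z|^2+O(|z|^4)$ is a smooth function of $|z|^2$. Since $\re\gamma_k=0$,
\begin{equation}\label{E1}
\mathcal E(m_z)=2\re g\,|z|^4+O(|z|^5).
\end{equation}

Next let $m=\one+\sum_{j=\pm1,\pm2}z_je_{jk}$, where the $z_j$ are complex and $|z_j|\le1/8$. The function $f=\log m$ has period $1/k$, so $\Gamma f=f-\sigma f'+\sigma^2f''+O_k(\sigma^3)$. Therefore
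\[
\mathcal E(m)=\int Am\,(\Gamma f-f)=-\sigma\int Am'-\sigma^2K\int\frac{(m')^2}{m}+O_k(\sigma^2K^{d+1}+\sigma^3K).
\]
We use \eqref{expand} twice, together with $m-\one=-\xi'$ and $\int H_m(\xi)\xi'=0$. Up to errors $O_k(K^{d+3})$,
\[ -\int Am'=-\int\tilde A'\xi'=-K\int\tilde A\xi'=K\int\tilde A'\xi=K^{d+2}\int\xi H_m(\xi). \]
Write $\omega=\omega_k$. Inserting the value of $\sigma=\sigma_k$ and using $\int\xi=0$, we get
\begin{equation}\label{E2}
\frac{\mathcal E(m)}{\sigma K^{d+2}}=\int\xi\big(\tfrac12+\xi\big)^{d-1}-\frac{\beta}{\omega^4}\int\frac{(m')^2}{m}+O_k(K).
\end{equation}
The remainder is analytic in the $z_j$. By Cauchy's estimate, when $m=m_z$ it contributes $O_k(K)(1+|\kappa|^2)$ to the coefficient of $|z|^4$. For $m=m_z$, direct expansion gives
\[
\int\xi^2=\frac{2|z|^2+\frac12|\kappa|^2|z|^4}{\omega^2},\qquad
\int\frac{(m')^2}{m}=\omega^2\Big(2|z|^2+\big(8|\kappa|^2-6\re\kappa+2\big)|z|^4\Big)+O(|z|^5).
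\]
The coefficients of $|z|^4$ in $\int\xi^3$ and $\int\xi^4$ are $O(|\kappa|\omega^{-3})$ and $O(\omega^{-4})$, and higher powers of $\xi$ contribute nothing at this order. Comparing \eqref{E1} with \eqref{E2},
\[
\frac{2\re g}{\sigma K^{d+2}}=-\frac{\beta}{\omega^2}\Big(\tfrac{15}2|\kappa|^2-6\re\kappa+2+\big(O(1/k)+O_k(K)\big)(1+|\kappa|^2)\Big).
\]
Now $\frac{15}2x^2-6x+2\ge\frac14(1+x^2)$ for all real $x$. So $\re g<0$, whatever the value of $\kappa$. We fix $k$ and $K$ accordingly. For the rest of this proof, constants may depend on them.

\medskip\noindent\emph{Step 4: A trap in total variation.}
Let $\gamma=\re\gamma_k$ and $\rho=|w|_{\mathbb Y}/|z|^{5/2}$. Consider the region
\[ \mathcal W=\{m\in\cP:\ 0<|z|\le r_0,\ |w|_{\mathbb Y}\le|z|^{3/2}\}. \]
For small $r_0$, \eqref{NF} gives the following in $\mathcal W$, with upper right derivatives for norms:
\begin{equation}\label{logz}
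\frac{d}{dt}\log|z|=\gamma+\re g\,|z|^2+O\big(|z|^3+|w|_{\mathbb Y}\big),\qquad
\frac d{dt}|w|_{\mathbb Y}\le-\frac{\gamma_*}2|w|_{\mathbb Y}+C|z|^3 .
\end{equation}
If $r_0$ and $|\gamma|$ are small, it follows that in $\mathcal W$,
\begin{equation}\label{rho}
\Big|\frac d{dt}\log|z|\Big|\le\frac{\gamma_*}{10},\qquad \frac{d\rho}{dt}\le-\frac{\gamma_*}4\Big(\rho-\frac14\Big).
\end{equation}
Fix a small $r_0$. Then fix $\sigma<\sigma_k$ so close to $\sigma_k$ that $\frac d{dt}\log|z|$ is bounded above by a negative constant when $r_0/2\le|z|\le r_0$ and $\rho\le1$. This is possible because $\re g<0$. As $\gamma>0$, we can next choose $r_1\in(0,r_0/8)$ such that $\frac d{dt}\log|z|\ge\gamma/2$ on $\mathcal W\cap\{|z|\le2r_1\}$. Define subsets of $\cP$ by
\[ \cV=\{r_1\le|z|\le r_0,\ \rho\le1\},\qquad \cV'=\{2r_1\le|z|\le r_0/2,\ \rho\le1/2\}. \]
These inequalities show that $\cV$ is forward invariant, and that $\Phi_t\cV\subset\cV'$ for all $t$ beyond some $T_1$. Moreover, for some $r_2>0$, every probability measure within total variation distance $r_2$ of $\cV'$ lies in $\cV$.

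\medskip\noindent\emph{Step 5: Passing to the weak topology.}
Write $m_t=\Phi_tm$ and $A_t=A(m_t)$. Then
\[ m_T=e^{-\int_0^TA_t\,dt}\,m+\int_0^Te^{-\int_t^TA_r\,dr}\,\nu*(A_tm_t)\,dt . \]
Because $\nu$ has a density of bounded variation, $\|\nu*\mu\|\le C\|\mu\|_*$ for all $\mu$. Together with Lemma \ref{lem_A}, this gives
\[ \|\Phi_Tm-\Phi_Tm'\|\le2e^{-KT/2}+C_T\|m-m'\|_*,\qquad m,m'\in\cP . \]
Choose an integer $T_0\ge T_1$ with $2e^{-KT_0/2}\le r_2/2$. Choose $\eta_0$ with $2C_{T_0}\eta_0\le r_2/2$, and let $\cT$ be the set of $m\in\cP$ at $\|\cdot\|_*$-distance at most $\eta_0$ from $\cV$. Then $\Phi_{T_0}\cT\subset\cV$, which proves (a). Since $|\hat m(k)|\ge r_1$ on $\cV$, we have $\one\notin\cT$ if $\eta_0$ is small enough.

For (b), note that $\cL^\delta(\one)=\delta A_0(1-|\hat\nu(k)|^2)\chi$. Hence, in total variation,
\[ \Phi_1^\delta\one=\one+\delta A_0\big(1-|\hat\nu(k)|^2\big)\int_0^1e^{t\mathsf L}\chi\,dt+O(\delta^2). \]
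As $|\hat\nu(k)|<1$ and $|\gamma_k|<1$, this measure has $|z|$ of exact order $\delta$, and $|w|_{\mathbb Y}=O(\delta^2)$. So it lies in $\mathcal W$, with $\rho|z|=O(\delta^{1/2})$. By \eqref{rho}, the quantity $(\rho-\frac14)^+|z|$ does not increase while the solution is in $\mathcal W$. For small $\delta$, the solution therefore stays in $\mathcal W$ until $|z|$ reaches $r_1$, which takes a finite time, and at that time $\rho\le1$. Thus $\Phi^\delta_T\one\in\cV$ for all large $T$, and (b) follows.\qed

\subsection{The Number of Busy Servers}

In this subsection and the next, $T$ and a small $\eta$ are fixed, and $t_*=T/\eps$. The notation $o(1)$ refers to $\eps\to0$ with $\lambda$ fixed. An event holds \emph{w.h.p.}\ if, for small $\lambda$, then small $\eps$ and then large $N$, its $\P^\delta$-probability is at least $1-e^{-cn}$, where $c>0$ depends only on $d,K,k,\sigma,T,\eta$. We may intersect any number of such events with a common $c$, provided that their number does not depend on $N$.

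Under $\P^\delta$, the points of the $\Pi_i$ and their types have the same law as under $\P$. If $Z$ is a counting process with compensator $\tilde Z$, then $\exp(Z-(e-1)\tilde Z)$ is a supermartingale, and so
\begin{equation}\label{count}
Z_t\le2\tilde Z_t+x\quad\text{with probability at least }1-e^{-x}.
\end{equation}

Let $I$ be the set of servers that at time $0$ hold exactly one long job, which arrived to an empty queue during $(t_*-M,0]$. This set is determined at time $0$, and these jobs remain present throughout $[0,t_*]$.

\begin{lemma}\label{lem_pop}
W.h.p., $B(t)\le(1+\eta)n$ for all $t\in[-M,t_*]$, $|I|\ge(1-\eta)n$, and at most $\eta n$ servers of $I$ receive another long job by time $t_*$.
\end{lemma}

\begin{proof}
Let $v^+$ be the job size with every medium size replaced by $1$, so that $\lambda^+=\Lambda\E v^+=\lambda+o(1)$. Let $\pi(r,x)$ be the probability that an $M/G/1$ queue with arrival rate $d\Lambda$, job sizes $v^+$ and initial work $x$ stays busy for longer than $r$. It is nondecreasing in $x$, and $\pi(r,0)=0$. Fix $t$ and $\theta>0$, and consider
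\[ Q(t')=\prod_{i=1}^N\Big(1+(e^\theta-1)\,\pi\big(t-t',V_i(t')\big)\Big),\qquad t'\le t . \]
The factor of a busy server has nonpositive drift, by the backward equation for $\pi$ and because $a_i\le d\Lambda$. Empty servers receive jobs at total rate at most $N\Lambda$. So the drift of $Q$ is at most $Q(t')N\Lambda(e^\theta-1)\E\pi(t-t',v^+)$.

We have $Q(t)=e^{\theta B(t)}$, and $\E Q(t')\to1$ as $t'\to-\infty$ by stationarity and bounded convergence. The mean busy period is $\int_0^\infty\E\pi(r,v^+)dr=\E v^+/(1-d\lambda^+)$. Hence
\[ \E^\delta e^{\theta B(t)}\le\exp\Big((e^\theta-1)\frac{N\lambda^+}{1-d\lambda^+}\Big). \]
For small $\lambda$ and $\eps$, Chernoff's bound gives $B(t)\le(1+\eta/2)n$ w.h.p. Apply this on a time grid of mesh $\eta\lambda/(8\Lambda)$. Each cell of the grid contains at most $\eta n/2$ arrivals w.h.p., which proves the first claim.

The number $Z_1$ of long arrivals in $(t_*-M,0]$ is Poisson with mean $(1+o(1))n$. Let $Z_2$ be the number of long jobs that join a nonempty queue during $(-M,t_*]$. When $B\le2n$ on this interval, the compensator of $Z_2$ is at most $N\Lambda p(M+t_*)(2\lambda)^d\le2(2\lambda)^dn$. So, for small $\lambda$, \eqref{count} gives $Z_2\le\eta n/4$ w.h.p. The remaining claims follow, since $|I|\ge Z_1-2Z_2$.
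\end{proof}

\subsection{Proof of Theorem \ref{thm_avg}}

It suffices to prove the bounds with $\eta$ multiplied by a constant that depends only on $d,K,k,\sigma,T$. In Steps 1--3, $C$ depends only on $d$. We work on the event of Lemma \ref{lem_pop}. There, \eqref{rates} gives $a_i\le d\Lambda(2\lambda)^{d-1}\le CK$ for all $i\in I$.

For $i\in I$, let $\ph_i(t)$ be $\ph_i(0)$ plus the sizes of the short jobs that join server $i$ in $(0,t]$. This agrees with \eqref{phase} until a second long job arrives. Let $m_t$ be the empirical probability measure of $(\ph_i(t))_{i\in I}$. By Lemma \ref{lem_pop},
\begin{equation}\label{mm}
\|m_t-m^N(t)\|\le C\eta,\qquad0\le t\le t_* .
\end{equation}
Fix an integer $J\geq1$ with $2^{-J}\le\eta$. Steps 1--3 concern a block $[r,r']\subset[0,t_*]$, where $r$ is an integer and $r'=r+J+3$.

\medskip\noindent\emph{Step 1: Most servers clear their short jobs periodically.}
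Give weight $\eps^2$ to each tiny point of $\Pi_i$ and weight $1$ to each medium point, whether or not it is accepted. Call server $i$ \emph{clean} if, for every $x\ge0$, the total weight in $[r'-x,r']$ is at most $\eps+\frac12(x-J-13)^+$.

The weight in $[r-10,r']$ is at most $\eps$ with probability $1-o(1)$. The mean weight per unit time is $o(1)$. So, by the maximal inequality for averages of a compound Poisson process, with probability $1-o(1)$ the weight in $[r-10-x,r-10]$ is at most $x/2$ for all $x$. Thus the $N$ servers are clean independently, each with probability $1-o(1)$, and w.h.p.\ at most $\eta n$ are not. Let $I'$ consist of the clean servers in $I$ that receive no second long job by time $t_*$. Then $|I\setminus I'|\le2\eta n$.

Let $i\in I'$ and $t\in[r,r']$. Let $\tau_0$ be the arrival time of the long job, and let $\tau_1<\dots<\tau_j$ be the ends of its slices up to time $t$. Put $x_l=t-\tau_{j-l}$ for $0\le l\le j$, and $x_{j+1}=x_j$. The queue was empty just before $\tau_0$. By Assumption \ref{asm_disc}, the short jobs present at the end of one slice of the long job leave before its next slice. So during $(t-x_l,t]$, the server spends at most $l+1$ time units on the long job, and the rest on short jobs that arrived after $t-x_{l+1}$. Since the server is clean,
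\[ x_l\le l+2+\tfrac12(x_{l+1}-10)^+,\qquad 0\le l\le j. \]
Downward induction gives $x_l\le2l+4$, and hence $x_1\le6$. So every short job present during the block arrived in $[r-6,r']$, and the total size of these jobs is at most $\eps$. In particular, throughout the block $R_i\le\eps$, and $\ph_i$ stays within $\eps$ of $\ph_i(r)$.

By \eqref{phase}, $b_i(t)$ stays within $2\eps$ of $t-\ph_i(r)$ modulo $1$. Slices of the long job therefore end within $2\eps$ of each point of $\ph_i(r)+\Z$, and nowhere else in the block. The short jobs then present leave within a further time $\eps$, after which the next slice runs without interruption. We obtain the following.
\begin{quote}
$(\ast)$ Let $i\in I'$, let $t\in[r+2,r']$ be more than $3\eps$ away from $\ph_i(r)+\Z$, and let $\psi$ be the last point of $\ph_i(r)+\Z$ before $t$. If no job joins server $i$ within time $3\eps$ of $\psi$, then $X_i(t)-1$ is the number of arrivals to server $i$ in $(\psi,t]$.
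\end{quote}

\noindent\emph{Step 2: An independent system.}
Let $s=s(\cdot\,;m_r)$, with corresponding rates $\alpha_j$. For $i\in I$, define a process $Y_i$ that is reset to $0$ at the times in $\ph_i(r)+\Z$. It increases by one at each point $(t,y)$ of $\Pi_i$ with $y\le\alpha_{Y_i(t-)}(t)$. We use it only for $t\ge r+1$. Given the past at time $r$, the $Y_i$ are independent, and $Y_i(t)\ge j$ with probability $\bar u_j(\ph_i(r),t)$. Put
\[ F(t)=\sup_{j\ge1}\Big|\frac{\#\{i\in I:Y_i(t)\ge j\}}{|I|}-s_j(t)\Big| . \]
By \eqref{seq}, the conditional mean of $F(t)^2$ is at most $\sum_js_j(t)/|I|\le1/|I|$. Changing one $Y_i$ changes $\int_{r+1}^{r'}F$ by at most $(J+2)/|I|$. The bounded differences inequality gives $\int_{r+1}^{r'}F\le\eta$ w.h.p.

The conditional mean of $\int_{r'-1}^{r'}\alpha_{Y_i(t)}(t)\,dt$ is $A(\ph_i(r);m_r)$. So, for each fixed bounded $f$, Hoeffding's inequality gives w.h.p.
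\begin{equation}\label{hoeff}
\Big|\frac1{|I|}\sum_{i\in I}f(\ph_i(r))\int_{r'-1}^{r'}\alpha_{Y_i(t)}(t)\,dt-\langle A(m_r)f,m_r\rangle\Big|\le\eta\|f\|_\infty .
\end{equation}

\noindent\emph{Step 3: Coupling.}
Define
\[ D(t)=\frac{\#\{i\in I:X_i(t)\ne1+Y_i(t)\}}{|I|},\qquad\Delta(t)=\frac1{|I|}\sum_{i\in I}|a_i(t)-\alpha_{Y_i(t)}(t)| , \]
and let $D_l$ and $\Delta_l$ be their integrals over $(l,l+1]$. At most $2\eta n$ busy servers lie outside $I$, so
\begin{equation}\label{Sj}
|S_{j+1}(t)/\lambda-s_j(t)|\le C\big(D(t)+F(t)+\eta\big),\qquad j\ge0 .
\end{equation}
As $\Lambda\lambda^{d-1}=K$, it follows from \eqref{rates} that $\Delta\le CK(D+F+\eta)$ for large $N$.

Call a point of $\Pi_i$, $i\in I$, \emph{faulty} if it is accepted by exactly one of the queue and $Y_i$, or if its time is within $3\eps$ of $\ph_i(r)+\Z$. For $r+1\le l<r'$, the number of faulty points in $(l,l+1]$ has compensator at most $|I|(\Delta_l+6\eps d\Lambda)$. By \eqref{count}, this number is w.h.p.\ at most $|I|(2\Delta_l+C\eta)$.

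Suppose $i\in I'$, $t\in[r+2,r']$ and $X_i(t)\ne1+Y_i(t)$. By $(\ast)$, either $t$ is within $3\eps$ of $\ph_i(r)+\Z$, or $\Pi_i$ has a faulty point in $(t-1,t]$. Hence, for $r+2\le l<r'$,
\[ D_l\le2\Delta_l+2\Delta_{l-1}+C\eta,\qquad \Delta_l\le CK(\Delta_l+\Delta_{l-1}+\eta). \]
If $K_0(d)$ is small, this gives $\Delta_l\le\frac12\Delta_{l-1}+C\eta$. Since $\Delta_{r+1}\le C$ and $2^{-J}\le\eta$, we conclude that w.h.p.
\begin{equation}\label{small}
\Delta_{r'-1}+D_{r'-1}\le C\eta .
\end{equation}

By Step 1, $\|m_t-m_r\|_*\le C\eta$ on the block. Combining \eqref{lip}, \eqref{mm}, \eqref{Sj} and \eqref{small} proves \eqref{avg2} on the interval $[r'-1,r']$, and hence on $[0,1]$ by stationarity. Combining \eqref{lip}, \eqref{hoeff} and \eqref{small} shows that for each fixed Lipschitz $f$, w.h.p.,
\begin{equation}\label{flux}
\Big|\int_l^{l+1}\Big(\frac1{|I|}\sum_{i\in I}a_i(t)f(\ph_i(t))-\langle A(m_t)f,m_t\rangle\Big)dt\Big|\le C\eta\|f\|_{BL}
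\end{equation}
for every integer $l$ with $J+2\le l<t_*$.

\medskip\noindent\emph{Step 4: The motion of the phases.}
Constants may now also depend on $K,k,\sigma,T$. Let $\|f\|_{BL}\le1$. Put $\delta(t)=\delta$ for $t\le1$, and $\delta(t)=0$ afterwards.

W.h.p.\ there are at most $2N\Lambda t_*$ arrivals in $(0,t_*]$. The tiny ones have total size at most $2NT\Lambda\eps=o(1)n$, so they change $\langle f,m_t\rangle$ by at most $\eta$. The changes due to medium jobs have compensator
\[ \eps\int_0^t\frac1{|I|}\sum_{i\in I}a_i(t')\,\cK^{\delta(\eps t')}f(\ph_i(t'))\,dt', \]
up to an error $C\eta$ from servers that have received a second long job. Stop the corresponding martingale when $B$ exceeds $2n$. Its jumps are at most $2/|I|$ in size, and their number has compensator at most $Cn$. By Bernstein's inequality for martingales, it stays within $\eta$ of zero w.h.p.

Apply \eqref{flux} to $\cK^0f$ and $\cK^\delta f$. The first $J+2$ unit intervals, and any fractional interval, contribute $o(1)$. Let $f$ range over a finite subset of $\{\|f\|_{BL}\le1\}$ that is $\eta$-dense in the uniform norm. We obtain, w.h.p.,
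\[ \sup_{t\le T}\Big\|m_{t/\eps}-m_0-\int_0^t\cL^{\delta(t')}(m_{t'/\eps})\,dt'\Big\|_*\le C\eta . \]
Since $\cL^\delta$ is Lipschitz for $\|\cdot\|_*$, Gronwall's inequality and \eqref{mm} give \eqref{avg1}.\qed

\subsection{Proof of Theorem \ref{thm_main}}

Take $k$, $K\le K_0(d)$, $\sigma$, $\cT$, $T_0$ and $\eta_0$ from Theorem \ref{thm_trap}. We apply Theorem \ref{thm_avg} three times, with parameters that depend only on $d$. We then take $\lambda$, and after it $\eps$, small enough for all three applications.

\medskip\noindent\emph{The trap is rarely entered.}
Apply \eqref{avg1} with $T_0$, $\eta_0$ and $\delta=0$, and call the resulting exponent $c_1$. By Theorem \ref{thm_trap}(a),
\[ \P\{m^N(0)\in\cT,\ m^N(T_0/\eps)\notin\cT\}\le e^{-c_1n}. \]
As $m^N(0)$ and $m^N(T_0/\eps)$ have the same law, the opposite transition has the same probability. So for every positive multiple $T$ of $T_0$,
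\begin{equation}\label{enter}
\P(E_T)\le\frac T{T_0}e^{-c_1n},\qquad\text{where }E_T=\{m^N(0)\notin\cT,\ m^N(T/\eps)\in\cT\}.
\end{equation}

\noindent\emph{The trap is easily entered from the uniform state.}
Fix $\delta>0$ so small that $2^dK\delta^2\le c_1/2$ and Theorem \ref{thm_trap}(b) applies, and take $T$ from that statement. There is an open neighborhood $U$ of $\one$ in $\cP$, disjoint from $\cT$, on which $\|\Phi_T^\delta m-\Phi_T^\delta\one\|_*\le\eta_0/2$. Apply \eqref{avg1} with $T$ and $\eta_0/2$, and call the exponent $c_2$. Since $\P^\delta$ and $\P$ agree up to time $0$,
\[ \P\{m^N(0)\in U\}\le\P^\delta(E_T)+e^{-c_2n}. \]

Let $\mathcal R=d\P^\delta/d\P$. It is the product, over the modified jobs, of the densities $d\nu_\ph^\delta/d\nu$. Under $\nu$, each density has mean $1$ and second moment at most $1+\delta^2$. Modified jobs arrive during a time of at most $1/\eps$, at total rate at most $\eps N\Lambda(2\lambda)^d=\eps2^dKn$. Hence
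\[ \E\mathcal R^2\le\exp(2^dK\delta^2n)\le e^{c_1n/2}. \]
The Cauchy--Schwarz inequality and \eqref{enter} now give
\begin{equation}\label{notU}
\P\{m^N(0)\in U\}\le(T/T_0)^{1/2}e^{-c_1n/4}+e^{-c_2n}.
\end{equation}

\noindent\emph{Nonuniform phases make the queue lengths oscillate.}
By \eqref{lip}, the function
\[ m\mapsto\inf_a\int_0^1|s_1(t;m)-a|\,dt \]
is continuous on $\cP$. If it vanishes at $m$, then $s_1$ is constant, and \eqref{s1} forces $m=\one$. So it is at least some $2c_0>0$ on the compact set $\cP\setminus U$. Apply \eqref{avg2} with $\eta=c_0$. Together with \eqref{notU}, this gives $c_3>0$, depending only on $d$, such that for large $N$,
\[ \P\Big\{\inf_a\int_0^1|S_2(t)-a|\,dt\ge c_0\lambda\Big\}\ge1-e^{-c_3n}. \]
Change the unit of time so that the mean job size is one. The arrival rate becomes $\lambda N$, the quantum becomes $q=1/\E v$, and we obtain \eqref{main1} with $c=\min(c_0,c_3)$.

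Finally, take $a=\E S_2(0)$ in \eqref{main1}. By stationarity, $\E|S_2(0)-\E S_2(0)|\ge c\lambda(1-e^{-c\lambda N})$, so $\liminf_N\operatorname{Var}S_2(0)\ge c^2\lambda^2$. By exchangeability, this variance differs by at most $1/N$ from the covariance in \eqref{main2}.\qed

\section{Discussion and Future Work}\label{sec_disc}

Theorem \ref{thm_main} shows that asymptotic independence under $SQ(d)$ cannot be deduced from locality of the discipline, even if one adds that $d=2$, that the hazard rate is bounded, and that the load is below a small universal constant. The periodicity comes from the scheduler, and two random choices are enough to couple the schedulers of different servers. In particular, a mean-field fixed point for time-sliced servers need not describe the stationary network.

The result has limits. The service distribution depends on $\lambda$ and has three widely separated scales, so there is no conflict with light-traffic theorems for a fixed distribution. The constant $c$ is small, and we make no claim about the size of the effect in practice. We have not treated loads above $\lambda_0$, where servers with several long jobs are no longer negligible.

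The argument also needs a job that is repeatedly preempted, and so it does not apply to FIFO service. Whether the ansatz holds for $SQ(2)$ with FIFO service and every service distribution, which is the setting of \cite{ALR}, remains open. Theorem \ref{thm_main} shows that a proof would have to use the discipline in an essential way.

\end{document}
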